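\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=22mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\title{Degree sequences of graphs without a given tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, asymptotically, the best monotone degree sequence condition which forces every $k$-edge tree whose colour classes both have at least $k/4$ vertices. It is a single linear inequality, and it is the same as the condition which forces the $k$-edge path. For less balanced trees the statement is false, and we prove a corrected inequality which holds for all trees. Nothing is assumed about the density of the host graph or the degrees of the tree. Approximate versions of the Loebl--Koml\'os--S\'os and Klimo\v{s}ov\'a--Piguet--Rozho\v{n} Conjectures are special cases.
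\end{abstract}

\section{Introduction}
What do we need to know about the degrees of a graph in order to be sure that it contains every tree with $k$ edges? Minimum degree $k$ is enough, by a greedy argument. Much of the work on embedding trees has been driven by conjectures saying that far less is needed. The oldest, due to Erd\H{o}s and S\'os, says that average degree above $k-1$ is enough. It is now a theorem: a short proof was found in 2026 by GPT-6 Astra (see Riordan and Scott~\cite{RS}, and see Reed and Stein~\cite{ReS} for another approach in dense graphs). The next two conjectures concern graphs whose average degree may be only about $k/2$.

\begin{conjecture}[Loebl, Koml\'os, S\'os, see \cite{EFLS}]\label{LKS}
If at least half of the vertices of $G$ have degree at least $k$, then $G$ contains every $k$-edge tree.
\end{conjecture}

\begin{conjecture}[Klimo\v{s}ov\'a, Piguet, Rozho\v{n}, see \cite{Roz}]\label{KPR}
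If $\delta(G)\ge k/2$ and at least $|G|/(2\sqrt k)$ vertices have degree at least $k$, then $G$ contains every $k$-edge tree.
\end{conjecture}

Conjecture~\ref{LKS} is known for paths~\cite{BLW} (see~\cite{LMN} for related results) and for large dense graphs~\cite{Coo,HP}. An approximate version for all graphs was proved by Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi in a series of four papers~\cite{HKPSSS}. Conjecture~\ref{KPR} was recently proved approximately for dense graphs by Davoodi, Piguet, \v{R}ada and Sanhueza-Matamala~\cite{DPRS}.

Pokrovskiy~\cite{Pok} found a general way to pass from dense to sparse host graphs. His hyperstability theorem says that if $T$ has bounded degree, then every $n$-vertex $T$-free graph is within $o(kn)$ edges of a graph whose components have vertex covers of order $3k$. It is used in~\cite{DPRS} to extend their result to bounded degree trees in sparse graphs. Hyperstability fails for trees with large degrees, and Pokrovskiy singles out arbitrary trees as the main problem left open.

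In this paper we treat arbitrary trees in arbitrary graphs, and we look at the whole degree sequence rather than one statistic of it.

\begin{theorem}\label{main}
Let $\eps>0$ and let $k$ be sufficiently large. Let $T$ be a $k$-edge tree and $G$ an $n$-vertex graph with no copy of $T$. Put
\[L=\{v:d(v)\ge(1+\eps)k\},\qquad S=\{v:d(v)<(1+\eps)k/2\},\qquad M=V(G)\setminus(L\cup S).\]
\begin{enumerate}[(i)]
\item If both colour classes of $T$ have at least $k/4$ vertices, then
\[\sum_{v\in L}\Big(\frac{2d(v)}k-1\Big)\le |S|+\eps n.\]
\item For every $T$,
\[\sum_{v\in L}\Big(\frac{2d(v)}k-1\Big)\le |S|+\min\Big(|M|,\frac{|L|}2\Big)+\eps n.\]
\end{enumerate}
\end{theorem}

Thus vertices of degree above $k$ have to be paid for by vertices of degree below $k/2$, at a rate which grows with their degree. We now explain in what sense (i) is a complete answer, what (ii) implies, and why the two parts must differ.

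\subsection{Application: paths are the hardest trees to force}
Let $q=\lfloor(k-1)/2\rfloor$. By a \emph{split graph} we mean a $q$-clique joined completely to an independent set. Split graphs and cliques of order at most $k$ contain no $k$-edge path. Cliques, and split graphs of order at least $2k$, attain (i) up to the error term. In fact they account for all degree sequences, much as complete multipartite graphs do in Erd\H{o}s's degree majorization theorem~\cite{Erd}.

\begin{corollary}\label{major}
Let $\eps\gg 1/k,\,k/n$, and let $T$ be as in Theorem~\ref{main}(i). For every $n$-vertex $T$-free graph $G$ there is a disjoint union $F$ of split graphs and cliques of order at most $k$, on the same vertex set, with $d_F(v)\ge d_G(v)-\eps k$ for all but $\eps n$ vertices $v$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{main} with $\eps'\ll\eps$. Ignore the at most $\eps n/4$ vertices of degree above $8k/\eps$. Round the other degrees in $L$ down to multiples of $\eps k/2$. Divide these vertices, apart from $O(k/\eps^2)$ of them, into groups of $q$ with a common rounded degree $x$. Make each group a clique and join it to its own $x-q$ vertices of $S$, for as long as $S$ lasts. Each member of a group needs $x/q-1\ge1/2$ vertices of $S$, and the total need is at most $|S|+2\eps'n$. So at most $4\eps'n+O(k/\eps)$ members go unserved. Divide all unused vertices into cliques of order $k$ and one smaller clique.
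\end{proof}

So, up to the error terms, any monotone degree sequence condition which forces the $k$-edge path forces all of these trees. Part (i) is a best possible condition in the sense of Chv\'atal's theorem on Hamilton cycles~\cite{Chv}.

\subsection{Application: approximate Loebl--Koml\'os--S\'os}
In the approximate form of Conjecture~\ref{LKS}, one can count the large vertices with weights equal to their degrees. The following contains the main theorem of~\cite{HKPSSS}.

\begin{corollary}
Let $\eps\gg1/k$. If the vertices of degree at least $(1+\eps)k$ in $G$ have degree sum at least $(1+\eps)k|G|/2$, then $G$ contains every $k$-edge tree.
\end{corollary}
\begin{proof}
Otherwise Theorem~\ref{main}(ii), applied with $\eps/2$, gives $\sum_{v\in L}2d(v)/k\le|L|+|S|+|M|+\eps n/2=(1+\eps/2)n$.
\end{proof}

\subsection{Application: approximate Klimo\v{s}ov\'a--Piguet--Rozho\v{n}}
In the approximate form of Conjecture~\ref{KPR}, the minimum degree condition can be replaced by a count. The case where there are no small vertices and $G$ is dense is the main theorem of~\cite{DPRS}.

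\begin{corollary}\label{two}
Let $\eps\gg1/k$. Suppose that $G$ has $s$ vertices of degree below $(1+\eps)k/2$, and at least $2s+\eps|G|$ vertices of degree at least $(1+\eps)k$. Then $G$ contains every $k$-edge tree.
\end{corollary}
\begin{proof}
Otherwise Theorem~\ref{main}(ii), applied with $\eps/3$, gives $|L|\le2|S|+2\eps n/3$.
\end{proof}

\subsection{Very unbalanced trees}\label{example}
We show that $k/4$ in Theorem~\ref{main}(i) cannot be replaced by $k/5$. We also show that the coefficient of $|L|$ in (ii) and the factor $2$ in Corollary~\ref{two} are optimal.

Fix an integer $r\ge4$ and put $b=1/(r+1)$. Let $T$ have a centre with $bk$ children, each of which has $r$ leaves. Put $\xi=(1/2-2b)/(r-1)$, and let $\lambda>0$ be tiny with $b/\lambda$ an integer. We give all sizes in units of $k$. For $1\le j\le b/\lambda-3$ take disjoint sets with
\[|L_j|=\lambda,\qquad |I_j|=1-b-(r+2)\lambda,\qquad |X_j|=1/2+\lambda,\]
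and take $X_j'\subseteq X_j$ of size $\xi$. Take one further set $S$ of size $b-\xi+(r+3)\lambda$. Join $I_j$ to $X_j$, and join $L_j$ to $I_j\cup X'_j\cup S$. For $\eps\ll\lambda$, the sets $L=\bigcup L_j$ and $S$ are those of Theorem~\ref{main}.

This graph is $T$-free. The centre cannot be in $S$, where degrees are below $b$. If it is in $I_j$ or $X_j$, there is room for at most $\max(|I_j|,|X_j|)+\lambda+r\lambda$ leaves. If it is in $L_j$ and has $c\le\xi$ children in $X_j'$, there is room for at most $|X_j|-c+|L|+rc$ leaves. Both numbers are less than the $1-b$ required. As $\lambda\to0$, the ratio $|L|/|S|$ tends to $2(r-1)/(r+1)$. This is $6/5$ for $r=4$, and tends to $2$ as $r\to\infty$.

\section{Proof overview}
Deleting boundedly many vertices, called seeds, cuts $T$ into tiny trees, called shrubs. The shrubs form two forests, according to the colour of the seeds they hang from. If we remember only the sizes of the colour classes of these forests, then embedding $T$ becomes a linear program attached to an edge $uv$ of $G$. One forest has to be spread over the walks $uxy$ and the other over the walks $vxy$, without overloading any vertex. Embedding trees from two adjacent clusters and a matching goes back to Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}, and to Piguet and Stein~\cite{PS}. Our linear program is a version of the skew-matching pairs of~\cite{DPRS}.

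In Section~\ref{secfrac} we prove an exact fractional form of Theorem~\ref{main}. A discharging argument finds an edge $uv$ whose small neighbours can all be covered by one matching. If the matching extends to enough of $N(u)$, then we are done quickly. Otherwise we try to put the less balanced forest at $u$. If this fails, the dual solution supplies a new neighbour of $u$ at which that forest fits. The number $1/4$ enters only in this last step.

The rest of the paper turns fractional solutions into a copy of $T$. In Section~\ref{secgood} we apply the fractional theorem to a random sample of $G$ of constant average degree. This shows that many edges of $G$ have well spread solutions. The remaining difficulty is that $T$ has many seeds, and the solutions belonging to different edges need not be compatible. In Section~\ref{secproof} we distinguish two situations. If short walks from some vertex stay inside a set of order $O(k)$, then the regularity lemma applies there. If short walks can always escape, then each group of adjacent seeds can be sent to a fresh part of $G$.

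This dichotomy plays the role that hyperstability plays in~\cite{Pok}. The gap in the degree sequence and the extraction of dense spots are taken from~\cite{HKPSSS}, whose authors credit the approach to work of Ajtai, Koml\'os, Simonovits and Szemer\'edi.

\section{Preliminaries}
We write $x\gg y$ to mean that $y$ is sufficiently small in terms of $x$, and we omit inessential floors and ceilings. For functions on vertices we write $f(X)=\sum_{x\in X}f(x)$ and $\langle f,g\rangle=\sum_xf(x)g(x)$. We write $d_X(v)$ for $|N(v)\cap X|$.

\subsection{Basic results}
A graph with more than $kn$ edges has a subgraph of minimum degree at least $k$, and so contains every $k$-edge tree. We use the K\H{o}v\'ari--S\'os--Tur\'an Theorem in the following form: a bipartite graph with $O(k)$ vertices and $\Omega(k^2)$ edges contains any fixed $K_{q,q}$ once $k$ is large.

\begin{fact}\label{peel}
Let $\mathcal T$ be a nonempty finite set with maps $\pi_i:\mathcal T\to X_i$ for $1\le i\le r$. Then $\mathcal T$ has a nonempty subset in which every nonempty fibre of every $\pi_i$ has size at least $|\mathcal T|/(2r|X_i|)$.
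\end{fact}
\begin{proof}
Repeatedly delete smaller fibres. At most half of $\mathcal T$ is deleted.
\end{proof}

\begin{fact}\label{closure}
Let $J$ have all degrees in $[ck,Ck]$. Every $Z\subseteq V(J)$ lies in a set $Z^*$ of order at most $(1+3C/c)|Z|$ such that all degrees in $J-Z^*$ are at least $ck/3$.
\end{fact}
\begin{proof}
Repeatedly add to $Z$ a vertex with fewer than $ck/3$ neighbours outside it. Each step lowers the number of edges leaving the set by at least $ck/3$.
\end{proof}
We call $Z^*$ the \emph{closure} of $Z$ in $J$. Vertices of $Z$ which are not in $J$ are simply kept.

\begin{fact}\label{overlap}
Let $\ell_1,\ell_2,\dots$ be functions with values in $[0,c]$, where $c\ge1/2$. Then $\sum_i\ell_i$ exceeds $c+\sigma$ at no more than $(2/\sigma)\sum_{i\ne j}\langle\ell_i,\ell_j\rangle$ points.
\end{fact}
\begin{proof}
At such a point, $\sum_i\ell_i\sum_{j\ne i}\ell_j\ge\sigma\sum_i\ell_i\ge\sigma/2$.
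\end{proof}

We use Szemer\'edi's Regularity Lemma (see~\cite{KS}) as follows. Call a pair \emph{$(\eta,\alpha)$-dense} if it is $\eta$-regular with density at least $\alpha$. Let $\eta\le\alpha$. Every large vertex set $Y$ contains boundedly many disjoint clusters of equal size $\Omega_\eta(|Y|)$, such that all but $5\alpha|Y|^2$ edges inside $Y$ lie in $(\eta,\alpha)$-dense pairs of clusters. The clusters can be chosen to respect a given bipartition of $Y$. If $(X,X')$ is $\eta$-regular with density $\alpha'$, and $h:X'\to[0,1]$, then
\begin{equation}\label{cut}
\sum_{x\in X}\big|h(N(x)\cap X')-\alpha'h(X')\big|\le2\eta|X||X'|.
\end{equation}

\subsection{Cutting the tree}
Given a set $W\subseteq V(T)$ of \emph{seeds}, the components of $T-W$ are \emph{shrubs}. A shrub adjacent to one seed is an \emph{end shrub}. A shrub adjacent to two seeds is an \emph{inner shrub}, and its \emph{spine} is the part of the path between these seeds which lies in the shrub. The following is a variant of the fine partitions of~\cite{HKPSSS,HP}.

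\begin{lemma}\label{cuttree}
Let $\beta,\gamma\gg1/m\gg1/k$. Every $k$-edge tree has a set of at most $m$ seeds, and a labelling $V_1,V_2$ of its colour classes, with the following properties.
\begin{enumerate}[(a)]
\item Every shrub is an end shrub or an inner shrub, and has at most $\beta k$ vertices.
\item Inner shrubs are adjacent only to seeds in $V_1$. The shrubs at seeds in $V_2$ have no more vertices in total than the shrubs at seeds in $V_1$.
\item Every spine has at least $30$ vertices. The subtrees hanging from the first ten and last ten vertices of all the spines have at most $\gamma^4k$ vertices in total.
\end{enumerate}
\end{lemma}
\begin{proof}
Root $T$, and repeatedly cut off a lowest vertex whose remaining subtree has more than $\beta k$ vertices. Take as seeds these vertices and the branch vertices of the subtree that they span. This gives (a).

Let $\ell=1000/\gamma^4$. If a spine has at most $\ell$ vertices, make them all seeds. In a longer spine, choose among the first $\ell/3$ vertices twenty consecutive ones from which at most a $100/\ell$ proportion of the shrub hangs. Make all earlier spine vertices seeds, and do the same at the other end.

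Label the classes so that the end shrubs at seeds in $V_2$ have the smaller total order. Finally, whenever a spine ends next to a seed in $V_2$, make its end vertex a seed. This creates no end shrubs at seeds in $V_2$.
\end{proof}

\section{Fractional forests}\label{secfrac}
In this section every vertex has a positive \emph{capacity}. We write $|X|$ for the total capacity of $X$, put $d(v)=|N(v)|$, and weight all sums over vertices by capacity. We freely split a vertex into twins which share its capacity. In particular, a set has subsets of every smaller size.

A \emph{fractional forest} is a pair $A=(a_1,a_2)$ of positive numbers. Its size is $|A|=a_1+a_2$, and its \emph{parts} are its multiples $\theta A$ with $0\le\theta\le1$. To \emph{place $A$ at $z$} is to choose a probability distribution on the walks $zxy$. A walk of probability $\theta$ puts \emph{odd load} $\theta a_1$ on $x$ and \emph{even load} $\theta a_2$ on $y$. No vertex may receive more load than its capacity. The vertex $z$ \emph{carries} $A$ if this can be done. An edge \emph{carries} $A$ and $B$ if they can be placed simultaneously at its two ends, in one order or the other.

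Vertices of huge degree will be modelled by a \emph{reservoir}. Given a finite graph $\Gamma$ with capacities and a function $p:V(\Gamma)\to[0,1/2)$, add a set $H$ which we identify with $[0,1/2]$, cut into finitely many intervals. Join each $v$ to $[0,p(v)]$, and join $H$ to one more new vertex of capacity $1$. Degrees and walks refer to this larger graph. Let
\[
\begin{array}{c|ccc}
 &x<1/2&1/2\le x<1&x\ge1\\\hline
\varphi_1(x)&-1&0&2x-1\\
\varphi_2(x)&-1&0&2x-3/2\\
\varphi_3(x)&-1&-1&2x-1
\end{array}
\]

\begin{theorem}\label{frac}
Let $A=(a_1,a_2)$ and $B=(b_1,b_2)$ satisfy $|A|+|B|=1$. Let $\varphi\in\{\varphi_1,\varphi_2,\varphi_3\}$, where $\varphi_1$ is allowed only if $a_1+b_2\ge1/4$ and $a_2+b_1\ge1/4$. Suppose that
\[\sum_{v\in V(\Gamma)}\big(\varphi(d(v))+2p(v)\big)>0.\]
Then either some edge of $\Gamma$ carries $A$ and $B$, or some non-isolated vertex $v$ of $\Gamma$ with $p(v)>0$ carries each of the two forests whose size is at most $1/2$.
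\end{theorem}

\subsection{Matchings}
A \emph{matching} is a family of disjoint \emph{pairs}. A pair consists of two adjacent vertices of equal capacity, which we call the size of the pair. Its two ends are \emph{partners}. Because of splitting, this is the same thing as a fractional matching. If a pair of size $\sigma$ has $j\in\{1,2\}$ ends in $N(z)$, then any forest of size $j\sigma$ can be placed at $z$ inside the pair. For $j=2$, use both directions equally.

\begin{lemma}\label{match}
Let a matching cover $U\subseteq N(u)$ and $U'\subseteq N(v)$, where $|U|\ge|A|+|B|$.
\begin{enumerate}[(a)]
\item If $|U'|\ge|A|+\min(b_1,b_2)$, then $A$ can be placed at $v$ and $B$ at $u$, inside the pairs. If no pair has both ends in $U'$, then $|U'|\ge\max(a_1,a_2)+\min(b_1,b_2)$ is enough.
\item If $|U'|\ge(|A|+|B|)/2$, then the two forests can be placed at $u$ and $v$ in some order, inside the pairs.
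\end{enumerate}
\end{lemma}
\begin{proof}
Call a pair \emph{tight} if it has both ends in $U$ and exactly one in $U'$. Let the tight pairs have total size $\sigma$, and put $\pi=|U'|-\sigma$. Every other pair meeting $U'$ has at least as many ends in $U'$ as in $U$. So these pairs can take a part of size up to $\pi$ of the forest at $v$ \emph{without waste}, meaning that the pairs used contain no more of $U$ than the load placed on them. If the whole forest at $v$ is placed without waste, possibly along with part of the other forest, then the rest of the other forest fits on the unused pairs meeting $U$.

(a) Use the pairs which are not tight first. We may assume that a part $A'=(a_1',a_2')$ of $A$ remains, and then $\sigma\ge\max(a_1',a_2')+\min(b_1,b_2)$. For the second statement of (a), note here that these pairs can take a $\pi/\max(a_1,a_2)$ proportion of $A$. Now spread $A'$ evenly over tight pairs, together with a part of $B$ whose larger side goes to the ends holding the smaller side of $A'$. Take just enough of $B$ to make the loads on the two ends equal, or all of $B$ if this is impossible. Tight pairs of total size at most $\sigma$ suffice. Either they are filled exactly, so there is no waste, or both forests have been placed.

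(b) If one forest has size at most $\pi$, put it at $v$. Otherwise let $A',B'$ be parts of sizes $|A|-\pi$ and $|B|-\pi$. By symmetry assume that $|b_1'-b_2'|\ge|a_1'-a_2'|$. Then
\[\max(a_1',a_2')+\min(b_1',b_2')\le(|A'|+|B'|)/2\le\sigma,\]
and a part of $B'$ is enough to make the loads equal. Conclude as in (a).
\end{proof}

\begin{lemma}\label{subst}
Let $U'\subseteq N(v)$, and let a matching cover all vertices of $U'$ of degree less than $|U'|$. Then $v$ carries every forest of size at most $|U'|$. If the matching also covers $U$, then Lemma~\ref{match}(b) and the first statement of Lemma~\ref{match}(a) still give placements, though not necessarily inside the pairs.
\end{lemma}
\begin{proof}
Enlarge the matching to a maximal one, and let $U''$ be the uncovered part of $U'$. For $x\in U''$ the set $N(x)$ is covered, and its partners include a set of size at least $|U''|$ outside $U'$. So we can assign to the vertices $x\in U''$ distinct vertices $\tilde x\notin U'$ of the same capacities, with $x$ adjacent to the partner of $\tilde x$. Pretend that $U'$ contains $\tilde x$ instead of $x$, and place the forests inside the pairs. Then move to $x$ any odd load which the forest at $v$ has put on $\tilde x$.
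\end{proof}

\subsection{Discharging}
We begin the proof of Theorem~\ref{frac}. Suppose that its conclusion fails. By symmetry, assume that $|b_1-b_2|\ge|a_1-a_2|$. Put $a=\max(a_1,a_2)$, $P=a_2+b_1$ and $Q=a_1+b_2=1-P$. Then
\begin{equation}\label{half}
a+\min(b_1,b_2)\le1/2.
\end{equation}
Call the case $b_2>1/2$, $P<1/4$ \emph{exceptional}. In that case put $t=|A|+b_1<1/2$, and otherwise put $t=1/2$. In both cases, each of $A,B$ which has size at most $1/2$ has size at most $t$.

Divide $V(\Gamma)$ into $S,M,L$ according to whether the degree is in $[0,1/2)$, $[1/2,1)$ or $[1,\infty)$, and put $K=L\cup M$. We may delete all edges inside $S$.

\begin{lemma}\label{discharge}
There are an edge $uv$ of $\Gamma$ with $p(u)=0$, and sets $U\subseteq N(u)$ and $U'\subseteq N(v)$ of sizes $1$ and $t$, with the following properties. One matching covers $U\cap S$ and all vertices of $U'$ of degree less than $t$. Moreover $|U\cap S|\le1/2$, and in the exceptional case $|U\cap S|\le t/2$.
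\end{lemma}
\begin{proof}
For $v\in K$ let $q(v)$ be the minimum of $\sum_{x\in U',\,d(x)<t}1/d(x)$ over all $U'\subseteq N(v)$ of size $t$. A subset of $S$ on which $1/d$ sums to at most $1$ can be covered by a matching: spread each of its vertices evenly over its neighbourhood. So Lemma~\ref{subst} and our assumption give
\begin{equation}\label{pq}
q(v)\ge1\quad\text{for all $v\in K$ with $p(v)>0$.}
\end{equation}

Give each $v\in V(\Gamma)$ the charge $\varphi(d(v))+2p(v)$. The \emph{debtors} are the vertices of $S$, and also those of $M$ if $\varphi=\varphi_3$. A debtor $x$ with $d(x)<t$ takes charge from each neighbour in $\Gamma$ at rate $1/d(x)$. Any other debtor takes charge from each neighbour in $L$ at rate $1/d_{L\cup H}(x)$. Vertices $x\in S$ have rate at least $2$. So they collect at most $1-2p(x)$, and end with nonpositive charge.

Let $c(v)$ be the charge taken from $v\in K$, and let $\kappa\in\{1,3/2\}$ be the constant in the last column of the table. The charge of $v$ is now at most
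\[(2d(v)-\kappa)1_L(v)+2p(v)-c(v).\]

Suppose that $q(v)>0$. Then fewer than $t$ neighbours of $v$ have degree at least $t$. Hence $d_K(v)+p(v)<1/2$ and $c(v)\ge q(v)+2(d(v)-t)$, so the charge of $v$ is at most $2p(v)-q(v)$. Let every such $v$ now take charge at rate $2q(v)$ from each neighbour in $K$. By \eqref{pq}, its charge is then at most $q(v)(2p(v)+2d_K(v)-1)\le0$.

Some vertex $u$ ends with positive charge. We must have $u\in K$ and $q(u)=0$. Hence $p(u)=0$, $u\in L$, and
\begin{equation}\label{pos}
c(u)+2\sum_{v\in N(u)\cap K}q(v)<2d(u)-\kappa.
\end{equation}
Since $c(u)\ge2d_S(u)$, we get $d_K(u)>1/2$, and a vertex $v\in N(u)\cap K$ minimizing $q$ has $q(v)<1$. Let $U'$ attain $q(v)$. Let $U\subseteq N(u)$ have size $1$ and contain as much of $K$ as possible. Let $c'$ be the charge taken from $u$ by $U\cap S$. If $U\cap S\ne\emptyset$, then $N(u)\setminus U\subseteq S$, so $c'\le c(u)-2(d(u)-1)$ and \eqref{pos} gives $c'+q(v)<2-\kappa$. In all cases, therefore, $c'+q(v)<1$ and $c'\le2-\kappa$. The rate of $x\in S$ is at least $1/d(x)\ge2$. So the required matching exists, and $|U\cap S|\le1/2$.

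Now consider the exceptional case, where $\varphi\neq\varphi_1$. If the odd load of $B$ lies in $L\cup H$, then its even load can be added greedily at the very end, because these vertices have degree at least $1$. Suppose that a neighbour $x$ of $u$ has $d_{L\cup H}(x)\ge t$. Put the odd load of $B$ in $N(x)\cap(L\cup H)$. Since $q(u)=0$, the vertex $u$ has $t=|A|+b_1$ neighbours of degree at least $t$, so $A$ can be added greedily at $u$. Then $ux$ carries both forests, a contradiction.

So all debtors adjacent to $u$ have rate at least $1/t$. If $\varphi=\varphi_2$, this gives $|U\cap S|\le tc'\le t/2$. If $\varphi=\varphi_3$, then \eqref{pos} gives $d_L(u)>1/2>t$. In that case place $A$ at $v$ by Lemma~\ref{subst}, and then put the odd load of $B$ in $N(u)\cap L$. This is again a contradiction.
\end{proof}

\subsection{Reduction to the case $b_2>b_1$}
Among the matchings given by Lemma~\ref{discharge}, take one which covers as much of $U$ as possible. Let $F_0$ be the uncovered part of $U$, so that $F_0\subseteq K$. We have $F_0\ne\emptyset$ by Lemma~\ref{subst}, used with Lemma~\ref{match}(a) in the exceptional case and with Lemma~\ref{match}(b) otherwise. By maximality, $N(F_0)$ is covered and no pair has both ends in $N(F_0)$.

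From now on we forget $v$ and $U'$. As long as an uncovered vertex of $U$ has a neighbour whose partner is outside $U$, rematch that neighbour to it. The sets $U\cap S$ and $N(F_0)$ stay covered, and still no pair has both ends in $N(F_0)$. If all of $U$ becomes covered, then Lemma~\ref{match}(b) applies to $u$ and a vertex of $F_0$. So we end with a nonempty uncovered set $F\subseteq F_0$ such that every vertex of $N(F)$ has its partner in $U\setminus N(F)$.

Fix this matching and a vertex $v^*\in F$. Fix a family $\cP$ of pairs, of total size $1/2$, each with a \emph{near} end in $N(v^*)$ and a \emph{far} end in $U$.

Suppose that $b_1\ge b_2$. We place $B$ at $u$ by repeating the following step. Take $x\in F$ with spare capacity, and $y\in N(x)$ in an unused pair. Fill $y$ with even load, fill its partner with odd load, and put the excess odd load on $x$. The used pairs have total size $\sigma\le b_2\le1/2$, so we can continue until $B$ is placed or $F$ is full. By \eqref{half}, the unused pairs of $\cP$ then have size at least $a+(b_2-\sigma)$. If $B$ is placed, then $A$ fits on these pairs at $v^*$. Otherwise all used vertices are full and the rest of $U$ is covered by unused pairs. Lemma~\ref{match}(a) then places $A$ at $v^*$ and the rest of $B$ at $u$.

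So we may assume that $\rho:=b_2/b_1>1$. Now \eqref{half} says that $a+b_1\le1/2$.

\subsection{The dual solution}
Maximize $\theta$ subject to placing $A$ at $v^*$ on the pairs of $\cP$ (with odd load on the near ends), and $\theta B$ at $u$ (with odd load in $U$). The value $\theta=0$ is feasible, and by assumption the optimum has $\theta<1$.

Linear programming duality gives prices $w\ge0$ on the vertices, and a number $c_A$, with the following properties.
\begin{itemize}
\item $w(x)/\rho+w(y)\ge1$ for all $x\in U$ and $y\in N(x)$, with equality on the walks used by $B$.
\item $a_1w(y)+a_2w(z)\ge c_A$ for every pair of $\cP$ with near end $y$ and far end $z$, with equality on the pairs used by $A$.
\item Every vertex of positive price is full, and the total price of all vertices is $c_A+\theta b_2$.
\end{itemize}
In particular:
\begin{itemize}
\item[$(*)$] However $A$ is placed on $\cP$, the capacity which it leaves unused has total price less than $b_2$.
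\end{itemize}
Define
\[Y=\{x:w(x)>0\},\qquad I=U\setminus Y,\qquad X=N(I),\qquad Z=\{x\in U:N(x)\not\subseteq Y\},\]
and put $\xi=|Z|$ and $\omega=1-|Y|$. Then $w\ge1$ on $X$, $w\ge\rho$ on $Z$, and $X\cap U\subseteq Z$. The total load is less than $1$, so the load outside $Y$ is less than $\omega$. Since $|U|=1$,
\begin{equation}\label{sizeI}
|I|=\omega+|Y\setminus U|.
\end{equation}
As $a+b_1\le1/2$, we can place $A$ on $\cP$ so as to avoid any given set of size $b_1$. So $(*)$ gives $\xi<b_1$.

\begin{claim}
$I\cap K\ne\emptyset$.
\end{claim}
\begin{proof}
First we show that the optimal solution never puts a side of $A$ of size $a$ on $Z$. Otherwise $c_A\ge a\rho$. The two prices in each pair of $\cP$ sum to at least $c_A/a$. So the total price is at least $c_A/(2a)\ge c_A(1+b_1/a)\ge c_A+b_2$, which is false.

Now suppose that $I\subseteq S$. Then $I$ is covered, and its partners lie in $X\subseteq Y$. The partners in $U$ lie in $Z$ and are full. Any load of $B$ on them is odd, and comes with a larger even load outside $Y$. Any load of $A$ on them comes with a larger load on $I$. So these partners have total size less than $\omega$. The other partners have total size at most $|Y\setminus U|$. This contradicts \eqref{sizeI}.
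\end{proof}

Fix $v\in I\cap K$. Then $N(v)\subseteq X$, and so $|X|\ge1/2$. Split $U\setminus Z$ into three sets. Let $U_0$ be its part in $K$. Let $S''$ consist of its vertices in $S$ whose partners are in $N(v)$, and let $S'$ consist of its other vertices in $S$.

\begin{claim}\label{ineq}
$|X|<Q$ and $(\rho-1)\xi+|S'|<Q-1/2$.
\end{claim}
\begin{proof}
Let $\cP'$ consist of the pairs of $\cP$ which avoid $Z$. They have total size $\sigma\ge1/2-\xi>a$. Spread $A$ evenly over $\cP'$. The far ends lie in $U\setminus Z$, so only odd load falls on $X$. Thus $(*)$ gives $|X|+(\rho-1)\xi-a_1<b_2$. Hence $|X|<Q$ and $(\rho-1)\xi<Q-1/2$. Using $a_2+b_1\le1/2$, we get $(\rho-1)\sigma\ge\rho/2-Q\ge\rho a_2-a_1$, that is,
\begin{equation}\label{resid}
1-a_2/\sigma\ge(1-a_1/\sigma)/\rho.
\end{equation}

Now include in the count the pairs which meet $S'$ and avoid $X$. Let their total size be $\sigma'$. If such a pair is not in $\cP'$, it adds at least $1$ per unit of size. Indeed, either it has an end in $Z$, for which we have counted only $\rho-1$, or we have counted neither end and its prices sum to at least $1$. If it is in $\cP'$, with near end $y$ and far end $z$, then by \eqref{resid} it adds at least $(1-a_1/\sigma)(w(y)+w(z)/\rho)\ge1-a_1/\sigma$.

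The total loss on $\cP'$ is still at most $a_1$. So $(*)$ gives $|X|+(\rho-1)\xi+\sigma'<Q$. Finally, $|S'|\le\sigma'+|X\setminus N(v)|\le\sigma'+|X|-1/2$.
\end{proof}

\begin{claim}\label{leaves}
$|I\setminus S'|+(\rho-1)\omega\ge b_2$.
\end{claim}
\begin{proof}
In the optimal solution $B$ puts load at least $1/2-|A|$ on $X$. Each unit of it comes with load at least $1/\rho$ outside $Y$. So $\rho\omega\ge1/2-|A|$. The partners of $I\cap S'$ lie in $X\setminus N(v)$, and so $|Y\setminus U|\ge|X|-\xi\ge1/2+|I\cap S'|-\xi$. By \eqref{sizeI}, the left side of the claim is at least $\rho\omega+1/2-\xi\ge1-|A|-b_1=b_2$.
\end{proof}

\begin{claim}\label{quarter}
$\xi+\max(0,|S'|-a)\le b_1$.
\end{claim}
\begin{proof}
We may assume that $x:=|S'|-a>0$. Put $E=Q-1/2-a$. Claim~\ref{ineq} gives
\[(\rho-1)\xi+x<E\le b_2-1/2\le(\rho-1)b_1/2.\]
So $b_2>1/2$ and $\xi<b_1/2$. In the exceptional case $|S'|\le t/2\le a+b_1/2$, and we are done. Otherwise $P\ge1/4$, and so $E=1/2-P-a\le P-a\le b_1$. Therefore $\xi/b_1+x/b_1\le((\rho-1)\xi+x)/E<1$.
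\end{proof}

\subsection{Exchanging the two forests}
We finish the proof of Theorem~\ref{frac} by showing that $A$ can be placed at $u$ and $B$ at $v$. Suppose not. By duality there are new prices whose total is less than the cost of every such placement, even of those which exceed capacities. Let $x_0$ be a cheapest vertex of $U_0$. Add a twin $x^*$ of $x_0$ with unlimited capacity. It is enough to place the forests in this larger graph with total load at most $|U_0|$ on $U_0\cup\{x^*\}$. Indeed, the load on $x^*$ then costs no more than the unused capacity of $U_0$, which is a contradiction.

To \emph{serve} a vertex $s\in S'\cup S''$ is to place a part of $A$ on its pair as follows. The larger side of this part fills $s$, and the smaller side goes to the partner. The only exception is when $a_2>a_1$ and the partner is not in $U$. Then the odd load goes to $s$, and the even load fills the partner. In either case the larger side lands outside $U_0$ and equals the size of the pair. Also, the partner receives no more than the even side of the part used.

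Carry out the following stages in order, each for as long as the relevant forest lasts.
\begin{enumerate}[(1)]
\item Serve $S'$.
\item Fill $S''\cap N(x_0)$ with even load of $A$, putting the odd load on $x^*$.
\item Fill the rest of $S''$ with even load of $B$, putting the odd load on the partners.
\item Serve whatever remains of $S''$.
\item Put the remaining even load of $B$ on $I\cap K$, and any overflow on $x^*$.
\item Place the rest of $A$ with odd load on $x^*$ and even load in $N(x_0)$.
\end{enumerate}

We check that stage (5) has room for its odd load. If this stage is needed, then stage (4) was void. Since $N(x_0)\subseteq Y$, stage (3) has filled $S''\cap I$. The set $I\cap K$ is untouched, because the partners of $S'\cup S''$ lie in $Y$. By Claim~\ref{leaves}, the overflow is at most $(\rho-1)\omega$. Both $N(x_0)$ and $N(v)$ lie in $Y$, so they share a set of size at least $\omega$. So far each vertex of $N(v)$ has used at most a $1/\rho$ proportion of its capacity. This leaves room for the odd load belonging to the overflow. Each $x\in I\cap K$ has at least $1-|X|>P\ge b_1$ common neighbours with $v$, and $N(v)$ holds only odd load of $B$. So the remaining odd load can be placed greedily.

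Next we check stage (6). If it is needed, then stage (2) was completed, so $N(x_0)$ holds no even load of $B$. The vertices served in stage (4) lie outside $N(x_0)$, and the odd load of stage (1) is at most $|S'|$. So the total demand on $N(x_0)$ is at most $b_1+a_2+|S'|<P+Q-1/2=1/2$, and there is room.

It remains to bound the load on $U_0\cup\{x^*\}$. Suppose that stages (2)--(4) dealt with all of $S''$. Then by Claim~\ref{quarter} the load elsewhere is at least
\[b_1+\min(a,|S'|)+|S''|\ge\xi+|S'|+|S''|=1-|U_0|.\]
Otherwise both forests ran out by stage (4), and the load on $U_0\cup\{x^*\}$ is at most $a_1$. Since $|U\cap S|\le1/2$, we have $a_1\le1/2-b_1\le|U_0|$. This proves Theorem~\ref{frac}.\qed

\section{Good edges}\label{secgood}
We return to ordinary graphs. Let $G$ and $T$ be a counterexample to Theorem~\ref{main}. Choose
\[\eps\gg\gamma\gg1/C\gg1/D\gg\delta_1\gg1/D'\gg\delta_2\gg\delta_3\gg\delta_4\gg\delta_5\gg\beta\gg1/m,\,1/C'\gg1/k.\]
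Since $e(G)\le kn$, we may assume that the vertices with degree in $(Ck,C'k]$ meet at most $\gamma kn$ edges. To arrange this, consider $2/\gamma$ successive choices of $C,\dots,C'$ with disjoint intervals $(C,C']$, and take the best. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $\gamma$, $C$ and $D$.

Apply Lemma~\ref{cuttree}, and root $T$ at a seed in $V_1$. Assign each shrub to the seed above it. A vertex of a shrub is \emph{odd} or \emph{even} according to its distance from that seed. Let $a_1-\gamma k$ and $a_2-\gamma k$ be the numbers of odd and even vertices in the shrubs of seeds in $V_1$. Define $b_1,b_2$ in the same way for $V_2$. Put $A=(a_1,a_2)$ and $B=(b_1,b_2)$, so that $|B|\le|A|$. If $T$ is as in Theorem~\ref{main}(i), then $a_1+b_2$ and $a_2+b_1$ are both at least $(|A|+|B|)/4$.

\subsection{Cleaning}
Let $H$ be the set of vertices of degree above $C'k$, so that $|H|\le2n/C'$. Let $G_0=G-H$.

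\begin{lemma}\label{clean}
After deleting at most $4\gamma kn$ edges, the following hold. The set $H$ is independent, and all other vertices have degree at most $Ck$. All nonzero degrees in $G_0$ are at least $\gamma k$. Each $z\in V(G_0)$ has a \emph{level} $p(z)<(k+1)/2$, which is a nonnegative multiple of $\gamma k$ with $p(z)\le d_H(z)\le p(z)+2\gamma k$. If $p(z)>0$, then every neighbour of $z$ in $H$ has at least $2k$ neighbours of level $p(z)$.
\end{lemma}
\begin{proof}
Delete the edges at vertices with degree in $(Ck,C'k]$, and the at most $k|H|$ edges inside $H$. Repeatedly delete the edges of $G_0$ at vertices whose degree in $G_0$ is below $\gamma k$. Put $p(z)=\max(0,\lfloor d_H(z)/\gamma k\rfloor-1)\gamma k$.

Now repeat two operations. If $h\in H$ has fewer than $2k$ neighbours of some positive level, delete its edges to them. If $d_H(z)<p(z)$, delete all edges from $z$ to $H$ and set $p(z)=0$. The first operation deletes at most $2k|H|C/\gamma$ edges in all. The second deletes at most $C/\gamma$ times as many, since $z$ must already have lost $\gamma k$ edges. Finally, if some level $j\ge(k+1)/2$ survived, we could embed $T$ greedily with its smaller class in $H$ and its larger class at level $j$.
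\end{proof}

\subsection{Routes}
A \emph{route at $z$} is one of the following:
\begin{itemize}
\item a pair $(x,y)$ such that $zxy$ is a walk in $G_0$, of \emph{weight} $k^{-2}$;
\item a pair $(x,*)$ with $x\in N_{G_0}(z)$ and $p(x)>0$, of weight $k^{-1}$;
\item the pair $(*,*)$, provided that $p(z)>0$, of weight $1$.
\end{itemize}
The last two kinds are \emph{reservoir routes}. A measure on routes is \emph{$D$-spread} if the mass of each route is at most $D$ times its weight.

Suppose that a forest with $o$ odd and $e$ even vertices uses such a measure. A route $(x,y)$ of mass $\theta$ puts odd load $\theta o$ on $x$ and even load $\theta e$ on $y$. A route $(x,*)$ puts odd load $\theta o$ on $x$ and load $\theta e$ on the level $p(x)$. The route $(*,*)$ puts load $\theta o$ on the level $p(z)$. The \emph{reservoir has slack $\sigma$} if, for each level $j>0$, the total load on the levels up to $j$ is at most $(1-\sigma)j$.

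An ordered edge $uv$ is \emph{good} if there are $D$-spread probability measures for $A$ at $u$ and for $B$ at $v$ which together put load at most $1-\gamma$ on each vertex, and leave the reservoir slack $\gamma$. A non-isolated vertex $v$ of $G_0$ with $p(v)>0$ is \emph{good} if the same holds for $B$ alone at $v$. We say \emph{very good} if this holds with $D/2$ and $2\gamma$ in place of $D$ and $\gamma$.

\begin{lemma}\label{many}
$G_0$ has at least $\gamma kn$ very good edges or at least $\gamma n$ very good vertices.
\end{lemma}
\begin{proof}
Let $1/C\gg1/\tau\gg1/D$, and put $k'=(1+5\gamma)(|A|+|B|)\in[k+1,(1+10\gamma)k]$. Keep each vertex of $G_0$ independently with probability $\tau/k$, and give it capacity $k/\tau$. Call the result $\Gamma$, and attach the reservoir given by $p$. We will apply Theorem~\ref{frac} to $(1+5\gamma)A$ and $(1+5\gamma)B$, in units of $k'$.

Suppose that $uv$ is not very good, and condition on $u$ and $v$ being kept. We claim that with probability at least $1-\gamma$ the two forests cannot be placed at $u$ and $v$ in this order.

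Regard the load on each vertex, and $1/j$ times the load on the levels up to $j$, as constraints. By the minimax theorem there is a probability distribution $w$ on the constraints such that all $(D/2)$-spread probability measures for $A$ and $B$ have $w$-average load above $1-2\gamma$. The \emph{cost} of a route is the $w$-average load when the whole of its forest uses it. Let $c_u$ be the least number such that the routes at $u$ of cost at most $c_u$ have total weight at least $2/D$, with $c_u=\infty$ if there is none. Define $c_v$ likewise. Then $c_u+c_v>1-2\gamma$. Call a route at $u$ or $v$ \emph{cheap} if it costs less than $c_u$ or $c_v$ respectively.

Let $X=\{u,v\}\cup\{z:w(z)>\sqrt\tau/k\}$, so that $|X|\le k/\sqrt\tau+2$. With probability at least $1-\gamma$, all of the following hold.
\begin{itemize}
\item No cheap route avoiding $X$ survives. The expected number which do is at most $4\tau^2/D$.
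\item The kept part of $X$ has capacity at most $\tau^{-1/4}k$. This follows from Markov's inequality.
\item The sum of $w(z)k/\tau$ over kept vertices $z\notin X$, plus the mass of $w$ on the level constraints, is at most $1+\gamma$. This sum has mean at most $1$ and variance at most $\tau^{-1/2}$.
\end{itemize}
A placement in $\Gamma$ gives probability measures on routes in the obvious way. Since $a_1,a_2,b_1,b_2\ge\gamma k$, the routes meeting $X$ have mass at most $\tau^{-1/4}/\gamma\le\gamma$. Adding up the costs of the other routes gives $(1+5\gamma)(1-\gamma)(1-2\gamma)\le1+\gamma$, which is false. This proves the claim. The same argument applies to $B$ alone, at a non-isolated vertex of positive level which is not very good.

Now suppose that the lemma fails. Delete from $\Gamma$ every edge which carries the two forests. Set $p(v)=0$ at every non-isolated vertex which carries $(1+5\gamma)B$. The conclusion of Theorem~\ref{frac} is then false for $\Gamma$.

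Sampling changes a degree by at most $k\sqrt{C/\tau}$ in expectation. So cleaning, sampling and these deletions lower the degrees of the vertices outside $H$ by at most $50\gamma kn$ in total, in expectation. Likewise the expectation of $\sum p(v)$ is within $50\gamma kn$ of the original degree sum of $H$. A vertex of $L$ or $M$ which loses less than $\eps k/4$ still has degree at least $k'$ or $k'/2$ respectively. Since $G$ violates Theorem~\ref{main}, there is a permitted $\varphi$ for which $\sum_{v\in\Gamma}(\varphi(d(v)/k')+2p(v)/k')$ has expectation at least $\eps n/2$. Some outcome now contradicts Theorem~\ref{frac}.
\end{proof}

We make three further adjustments.

First, we set aside some vertices. By Chernoff's bound and the Local Lemma, the non-isolated vertices of $G_0$ can be split into $100/\gamma$ classes so that each has a $(1+o(1))\gamma/100$ proportion of its neighbours in every class. Let $R$ be a random class, and let $G_1$ be the subgraph of $G_0$ induced by the other classes. With probability at least $1/2$, a given very good edge or vertex lies in $G_1$ and its measures give mass at most $\gamma/2$ to routes meeting $R$. Discard those routes and rescale. So we can fix $R$ such that $G_1$ has $\Omega(kn)$ good edges or $\Omega(n)$ good vertices, \emph{with all their routes in $G_1$}. From now on walks and routes are in $G_1$ unless we say otherwise. All degrees in $G_1$ lie in $[\gamma k/2,Ck]$, and every vertex of $V(G_1)\cup R$ has at least $\gamma^2k/200$ neighbours in $R$.

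Second, in the case of good edges, we take a random bipartition. We keep $\Omega(kn)$ good edges whose first ends are \emph{left} vertices and whose second ends are \emph{right} vertices. Call this graph $\cE$.

Third, we pass to a positive proportion of the good edges or vertices whose measures agree, to within $\gamma^4$, on the mass of each kind of reservoir route at each level. A \emph{standard measure} at $z$ is an average of the measures at $z$ which belong to the remaining good edges or vertices. If the shrubs of each seed use a standard measure of the appropriate side, or a smaller measure, then the reservoir has slack $\gamma/2$.

Finally, for $z,y\in V(G_1)$ put $f_z(y)=1_{N(z)}(y)+|N(z)\cap N(y)|/k$. Then $f_z(y)=f_y(z)=O(1)$ and $\sum_yf_z(y)=O(k)$. Moreover,
\begin{equation}\label{dom}
\text{a $D_*$-spread measure at $z$ gives mass $O(D_*f_z(y)/k)$ to the routes containing $y$.}
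\end{equation}

\section{Proof of theorem}\label{secproof}
\subsection{Plans}
We first describe what is needed in order to finish an embedding. Suppose that a subforest $T_0$ of $T$ is embedded with image $Z\subseteq V(G_1)\cup H$, where $|Z\cap H|\le20m$. Call the components of $T-V(T_0)$ \emph{pieces}, and their neighbours in $T_0$ \emph{anchors}. We identify anchors with their images. Suppose that there are at most $20m$ anchors, and that every piece has at most $\beta k$ vertices. Suppose that each piece either has a single anchor or is an inner shrub. Suppose also that every anchor in $H$ has at least $\sqrt{C'}k$ neighbours in $G_1$, and is the only anchor of its pieces.

\begin{definition}
A \emph{plan} gives each piece $F$ anchored in $G_1$ a measure $\mu_F$ of mass at most $1$ on the routes at its upper anchor $z_F$ which avoid $Z$. Pieces with the same upper anchor get the same measure, and the reservoir must have slack $\gamma/4$. The \emph{loss} of the plan is $\sum_F|F|(1-\|\mu_F\|)$. Its \emph{intensity} is the function $g=\sum_F|F|f_{z_F}/k$.
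\end{definition}

The next two lemmas are proved in the appendix. In both of them, $D_*\le D'$.

\begin{lemma}\label{pack}
Let $\gamma,1/C,1/D_*,\theta\gg\delta$, let $\gamma,1/C,1/D_*,1/K,\alpha\gg\eta$, and let $\delta,\eta,1/r\gg\beta$. Consider a $D_*$-spread plan of loss at most $\gamma^3k$, and at most $r$ disjoint clusters of order at least $k/r$. Suppose that the clusters have at most $Kk$ vertices in all, of which at most $20m$ are in $Z$. Suppose also that the following hold.
\begin{enumerate}[(a)]
\item Every vertex has odd load at most $1-\gamma/4$. Every cluster $X$ has load at most $(1-\gamma/4)|X|$.
\item Every route $(x,y)$ of positive mass is regular or free. It is \emph{regular} if $x$ and $y$ lie in clusters $X$ and $X'$ which form an $(\eta,\alpha)$-dense pair, and each anchor of the piece has at least $\alpha|X|$ neighbours in $X$. It is \emph{free} if it is not regular and $x$ has at least $\theta k$ neighbours at which $g<\delta$.
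\item Pieces with two anchors use probability measures on regular routes.
\end{enumerate}
Then $G$ contains $T$.
\end{lemma}

\begin{lemma}\label{point}
Suppose that every piece has one anchor. If a $D_*$-spread plan of loss at most $\gamma^3k/2$ puts load at most $1-\gamma/4$ on every vertex, then $G$ contains $T$.
\end{lemma}

\subsection{Placing adjacent seeds}
When we embed seeds into $\cE$, those in $V_1$ always go to left vertices and those in $V_2$ to right vertices.

\begin{lemma}\label{average}
Let $\gamma,1/r,1/q'\gg1/q\gg1/k$, and take at most $r$ disjoint clusters of order at least $k/r$. Every $K_{q,q}$ in $\cE$ contains a $K_{q',q'}$ with the following property. However we embed some of the seeds into it, and whichever of their shrubs we select, there are standard measures for these seeds such that
\begin{enumerate}[(a)]
\item at every vertex, the total odd load is at most $1-\gamma$, and so is the load due to any one seed;
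\item every cluster $X$ has load at most $(1-0.9\gamma)|X|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Colour each edge by the masses which its two measures give to the events $x\in X$ and $y\in X$, for all clusters $X$, rounded to within $\gamma^2/r$. The bipartite Ramsey theorem gives a monochromatic $K_{q',q'}$. Then (b) holds for any averages of the measures of its edges.

For a seed $s$, let $\lambda_s$ be its share of the odd vertices in the selected shrubs on its side. If there are no such vertices on one side, use any probability distribution on that side of the $K_{q',q'}$. Give $s$ the average, with weights $\lambda_{s'}$, of the measures at $s$ belonging to the edges $ss'$, where $s'$ runs over the other side. The total odd load is at most the average, with weights $\lambda_s\lambda_{s'}$, of the odd loads of the good edges $ss'$. The load due to one seed is also at most an average of loads of good edges. This gives (a).
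\end{proof}

A \emph{block} is a component of the forest induced by the seeds. The top vertex of every block is in $V_1$. A \emph{realization} of a block is an embedding of it into $\cE$, together with a $D'$-spread measure at each of its seeds, of mass between $1-\gamma^4$ and $1$. We require that the end shrubs of the block, using these measures, put load at most $1-\gamma/2$ on every vertex. We also require each measure to be at most a standard measure on the reservoir routes.

\begin{lemma}\label{biclique}
Let $1/m\gg1/q\gg1/k$. Every block has a realization inside every $K_{q,q}$ of $\cE$.
\end{lemma}
\begin{proof}
Let the vertices of the $K_{q,q}$ be $u_i$ and $v_i$, and put $F_i=f_{u_i}+f_{v_i}$. By Ramsey's theorem, we may pass to a large set of indices on which all the products $\langle F_i,F_j\rangle$ with $i\ne j$ agree to within $\delta_1^2k$. Let $\bar F$ be the average of these $F_i$. Expanding the square shows that the average over any large subset of the indices is within $O(\delta_1\sqrt k)$ of $\bar F$ in the Euclidean norm.

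Let $Y=\{\bar F\ge\delta_1\}$, enlarged if necessary to have at least $\gamma k/2$ vertices. Form $Y^+$ by adding all vertices with at least $\delta_1k$ neighbours in $Y$. Then $|Y^+|\le Kk$ with $K=O(\delta_1^{-2})$. Take $1/K\gg\alpha\gg\eta\gg1/D'$, and apply the regularity lemma to $Y^+$, respecting $Y$. Apply Lemma~\ref{average} with a large $q'$, and embed the block at random in the resulting $K_{q',q'}$.

Outside $Y$, the squared norm of $\bar F$ is $O(\delta_1k)$. So for the images $z,z'$ of two distinct seeds, the expected value of $\sum_{y\notin Y}f_z(y)f_{z'}(y)$ is $O(\delta_1k)$. By \eqref{dom} and Fact~\ref{overlap}, we can fix an embedding for which only $O(\delta_1k)$ vertices outside $Y$ have load above $1-2\gamma/3$. Discard the routes containing these vertices. Discard also the routes $(x,y)$ with $y\in Y$ which do not lie in an $(\eta,\alpha)$-dense pair. At each seed, $O(\delta_1k^2)$ of these routes have $x\notin Y^+$, and there are $O(\alpha K^2k^2)$ others. So each measure loses mass $O(\delta_1)$.

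It remains to smooth the even load on $Y$. Let $\psi(y)$ be $1-2\gamma/3$ minus the odd load on $y$. Then $\psi\ge\gamma/3$, and every cluster $X'\subseteq Y$ has even load at most $\psi(X')$. For each $(\eta,\alpha)$-dense pair $(X,X')$ with $X'\subseteq Y$ and density $\alpha'$, and for each of our measures $\mu$, replace the mass of the route $(x,y)\in X\times X'$ by
\[\mu(\{x\}\times X')\,\frac{\psi(y)}{\alpha'\psi(X')}.\]
The new measures are $O(1/\alpha)$-spread.

Note that $\mu(\{x\}\times X')=O(|X'|/k^2)$. Apply \eqref{cut} to $\psi$. This shows that the distribution of $x$ under each measure changes by $O(\eta K^2/\alpha)$ in total. Apply \eqref{cut} in the other direction, to the even load which each $x\in X$ sends to $X'$. This shows that the new even load on $Y$ exceeds $\psi$ by $O(\eta K^2k/\alpha)$ in total. So only $O(\eta K^2k/\alpha)$ vertices now have load above $1-\gamma/2$. Discard the routes containing them, and scale down any measure whose mass exceeds $1$.
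\end{proof}

\subsection{The three cases}
Call a walk of length $4$ \emph{thin} if its ends are joined by at most $\delta_5k^3$ walks of length $4$. Call a left vertex $u$ \emph{open} if at least one of the following holds:
\begin{itemize}
\item $p(u)>0$;
\item $u$ has at least $\delta_1k$ neighbours of positive level;
\item at least $\delta_1k^4$ thin walks start at $u$.
\end{itemize}
One of the three cases below occurs. In each of them we find a copy of $T$, which proves Theorem~\ref{main}.

\subsubsection*{Case 1: $\Omega(kn)$ edges of $\cE$ have a left end which is not open}
Restrict $\cE$ to a subgraph of these edges with minimum degree $\Omega(k)$, and fix a left vertex $u_0$ of it. Let $Y_0$ be the set of ends of the walks of length $4$ from $u_0$ which are not thin. Form $Y_{i+1}$ from $Y_i$ by adding all vertices with at least $\gamma k/4$ neighbours in $Y_i$. Put $Y=Y_4$, so that $|Y|\le Kk$ with $K=O(1/\delta_5)$. A walk of length $i\le4$ from $u_0$ which ends outside $Y$ extends in $\Omega(k^{4-i})$ ways to a thin walk. So there are only $O(\delta_1k^i)$ such walks.

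Call a vertex \emph{leaky} if it lies outside $Y$, or if for some $i\in\{1,2\}$ at least $\sqrt{\delta_1}k^i$ walks of length $i$ from it end outside $Y$. Of the $\Omega(k^2)$ paths $u_0vu$ in $\cE$, only $O(\sqrt{\delta_1}k^2)$ have $v$ or $u$ leaky. So $\cE$ has $\Omega(k^2)$ edges between vertices which are not leaky. These lie inside $Y$, and so they contain a $K_{q,q}$ with $q$ as large a constant as we like.

Take $1/K\gg\alpha\gg\eta\gg\beta$, and apply the regularity lemma to $Y$. By the pigeonhole principle we may assume that all left vertices of the $K_{q,q}$ have at least $\alpha|X|$ neighbours in the same clusters $X$. Use Lemma~\ref{average} to embed all the seeds, selecting all the shrubs.

Discard the routes which contain the image of a seed, and the routes $(x,y)$ which are not regular. At seeds in $V_1$, discard the reservoir routes too. No image of a seed is leaky, and no left vertex is open. So each measure loses mass $O(\sqrt{\delta_1}+\alpha K^2)$. Rescale the measures to have mass $1$. This gives a $2D$-spread plan which satisfies Lemma~\ref{pack} and has no free routes.

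\subsubsection*{Case 2: $\Omega(kn)$ edges of $\cE$ have an open left end}
In this case implicit constants may also depend on $\delta_1$. Keep $\Omega(kn)$ edges whose left ends are all open for the same reason. According to that reason, an \emph{exit} from $u$ is a path $uh$ with $h\in H$, a path $uxh$ with $x\in V(G_1)$ and $h\in H$, or a thin path of length $4$. Let $j\in\{1,2,4\}$ be the length of the exits. Each left vertex has $\Theta(k^j)$ of them.

A \emph{spot} is a subgraph of $\cE$ with at most $Ck$ vertices on each side and at least $\delta_3k^2$ edges. Take a maximal family of edge-disjoint spots. If they contain at least half of $\cE$, keep only their edges, and call $\cE$ \emph{dense}.

Otherwise keep only the other edges, and call $\cE$ \emph{sparse}. Then any two sets of order at most $Ck$ are joined by $O(\delta_3k^2)$ edges of $\cE$. So for $2\le i\le5$, only $O(\delta_3nk^i)$ walks of length $i$ have their ends adjacent in $\cE$, as we see by choosing the interior of the walk first. After deleting $O(\sqrt{\delta_3}kn)$ edges, we may assume in the sparse case that
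\begin{equation}\label{fewwalks}
\text{the ends of each edge of $\cE$ are joined by at most $\sqrt{\delta_3}k^{i-1}$ walks of length $i$, for $2\le i\le5$.}
\end{equation}

Consider triples consisting of an edge $uv\in\cE$, an exit from $u$, and a path $uxy$. Colour the vertices of $G$ at random with three colours. Keep the triples in which $v$ and the exit are red, $x$ is blue and $y$ is green. For some colouring $\Omega(nk^{j+3})$ triples remain. Apply Fact~\ref{peel} with the maps giving $u$, $v$, $x$, $y$ and the end of the exit. In the dense case use also the maps giving $(\Sigma,u)$ and $(\Sigma,v)$, where $\Sigma$ is the spot containing $uv$. These two maps take $O(n/\delta_3)$ values.

Restrict $\cE$ and the exits to those in surviving triples, and let $J$ be the graph formed by the surviving edges $xy$. Any one edge plays the role of $uv$, $ux$ or $xy$ in $O(k^{j+2})$ triples. So the following hold.
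\begin{itemize}
\item $\cE$ and $J$ have minimum degree $\Omega(k)$.
\item Each left vertex of $\cE$ has $\Omega(k)$ neighbours among the blue vertices of $J$, and conversely.
\item In the dense case, what remains of each spot has minimum degree $\Omega(\delta_3k)$.
\item If $j\le2$, then the end of each exit has $\Omega(C'k)$ neighbours in $G_1$.
\end{itemize}

\begin{claim}\label{escape}
Let $u$ be a left vertex of $\cE$, and let $|Y|\le k/\sqrt{\delta_5}$. There is a red path of length $2j$ in $G$ from $u$ to a left vertex of $\cE$ outside $Y$. It consists of two exits, and can be chosen to avoid any $O(m)$ given vertices other than $u$.
\end{claim}
\begin{proof}
Choose a random surviving triple at $u$, and let $z$ be the end of its exit. Then choose a random surviving triple whose exit ends at $z$, and let $u'$ be its left vertex. Any given vertex lies on either exit, other than as the vertex we started it from, with probability $O(1/k)$.

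If $j=4$, there are $\Omega(k^7)$ triples at $z$, and $O(\delta_5k^6)$ of them have a given $u'$. If $j\le2$, there are $\Omega(C'k^{j+3})$ triples at $z$, and $O(k^{j+2})$ of them have a given $u'$. So $u'\in Y$ with probability $O(\sqrt{\delta_5})$.
\end{proof}

\begin{claim}\label{sparse}
Suppose that $\cE$ is sparse. Let $\cE'\subseteq\cE$ have minimum degree $\Omega(k)$, and let $v$ be a right vertex of $\cE'$. Every block has a realization in $\cE'$ whose top vertex is adjacent to $v$, and which avoids any $O(m)$ given vertices.
\end{claim}
\begin{proof}
Send the top vertex to a random neighbour of $v$ in $\cE'$. Send every other seed to a random neighbour in $\cE'$ of the image of its parent. With probability $1-o(1)$ this map is injective and avoids the given vertices.

Let $z,z'$ be the images of distinct seeds $s,s'$, where $s'$ is at least as deep as $s$. We claim that $\langle f_z,f_{z'}\rangle$ has expectation $O(\sqrt{\delta_3}k)$. This product counts the walks of length $i\in\{2,3,4\}$ from $z$ to $z'$, with weights $O(k^{2-i})$. So if $s$ is the parent or a sibling of $s'$, the claim follows from \eqref{fewwalks}. Otherwise, condition on $z$ and on the image of the grandparent of $s'$. Only $O(k/\sqrt{\delta_3})$ vertices $y$ have $\langle f_z,f_y\rangle\ge\sqrt{\delta_3}k$. Since $\cE$ is sparse, two random steps reach one of them with probability $O(\sqrt{\delta_3})$. This proves the claim.

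Give each seed any standard measure. By \eqref{dom} and Fact~\ref{overlap}, for some outcome only $O(\sqrt{\delta_3}k)$ vertices have load above $1-\gamma/2$. Discard the routes containing them.
\end{proof}

We now realize the blocks from the top down, embedding the inner shrubs between them as we go. We leave out the subtrees hanging from the first $2j$ and the last two vertices of each spine. At any time, let $Z$ be the set of used vertices. Let $g=\sum_sn_sf_{z_s}/k$, where $s$ runs over the embedded seeds, $z_s$ is the image of $s$, and $n_s$ is the total order of its end shrubs. Put
\begin{equation}\label{Y0}
Y_0=Z\cup\{y:g(y)\ge\delta_2\}\cup\{y:\langle f_y,g+1_Z\rangle\ge\delta_2k\},
\end{equation}
so that $|Y_0|=O(k/\delta_2)$. For a set $Y$, form $Y^\dagger$ by adding the vertices of $G_1$ with at least $\delta_4k$ neighbours in $Y\cap V(G_1)$. Let $Y_1$ be the closure of $Y_0$ in $\cE$, and put $Y_{i+1}=Y_i^\dagger$ for $1\le i\le4$. Let $Y_6$ be the closure of $Y_5$ in $J$. Then $|Y_6^\dagger|\le k/\sqrt{\delta_5}$.

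Consider the next inner shrub, whose upper seed is at a left vertex $u$. By Claim~\ref{escape}, we can embed the first $2j$ spine vertices along a red path from $u$ to a left vertex outside $Y_6^\dagger$. This vertex has a blue neighbour in $J-Y_6$. Starting there, embed the shrub greedily in $J-Y_6$, as far as the third last spine vertex and including all subtrees hanging from this stretch of the spine. By parity, that spine vertex is blue. It lies outside $Y_5$, so we can send the last two spine vertices to an unused left vertex $u'\notin Y_4$ and an unused vertex $v'\in N_\cE(u')\setminus Y_3$.

Next, realize the block below this shrub on unused vertices outside $Y_1$, with its top vertex adjacent to $v'$. In the sparse case use Claim~\ref{sparse} with $\cE'=\cE-Y_1$. In the dense case take a spot containing $v'$. Within this spot, $v'$ has $\Omega(\delta_3k)$ neighbours outside $Y_2$, and each of them has $\Omega(\delta_3k)$ neighbours outside $Y_1$. These edges contain a $K_{q,q}$ on unused vertices, and Lemma~\ref{biclique} applies. The first block is realized in the same way, from any right vertex $v'$. Only $O(m)$ red vertices are ever used, so the process can be completed.

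Every block avoids the set $Y_0$ of its time. So by \eqref{dom}, the inner products of the loads of distinct blocks sum to $O(D'^2\delta_2k)$. By Fact~\ref{overlap}, only $O(D'^2\delta_2k)$ vertices have total load above $1-\gamma/4$.

Also, at the end $g(Z)=O(\delta_2k)$. To see this, split the contribution of each seed according to when the vertices of $Z$ were used. Those used before its set $Y_0$ was defined are handled by the third set in \eqref{Y0}. The shrub just above its block, and all the used red vertices, number only $O(\beta k)$. The later shrubs are handled by the second set in \eqref{Y0}.

Discard the routes which meet $Z$ or a vertex of load above $1-\gamma/4$. Give the zero measure to the subtrees which we left out. By Lemma~\ref{cuttree}(c), the loss is at most $2\gamma^4k+O(D'^3\delta_2k)\le\gamma^3k/2$. Lemma~\ref{point} gives a copy of $T$.

\subsubsection*{Case 3: there are $\Omega(n)$ good vertices}
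Consider the paths $hxy$ with $h\in H$, $x$ good and $xy\in E(G_1)$. After a random colouring, keep $\Omega(nk^2)$ of them with $x$ blue and $y$ green. Apply Fact~\ref{peel} to the three coordinates. The surviving edges $xy$ form a graph $J$ of minimum degree $\Omega(k)$. Each blue vertex of $J$ has $\Omega(k)$ surviving neighbours in $H$. Each surviving $h$ has $\Omega(C'k)$ blue neighbours in $J$.

Embed the seeds and inner shrubs from the top down. Define $Y_0$ by \eqref{Y0}, where $g$ now counts only the seeds in $V_2$. Send each seed in $V_1$ to an unused surviving vertex of $H$, adjacent to the image of its parent if it has one. Send each seed in $V_2$ to a blue vertex of $J$ outside $Y_0$, adjacent to the image of its parent, and give it the measure of that good vertex. Embed each inner shrub greedily in $J$, outside the closure of $Y_0$, starting at a blue neighbour of the image of its upper seed. Its spine then ends at a blue vertex. All these choices are possible because the closure has order $O(k/\delta_2)\ll C'k$.

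The end shrubs of the seeds in $V_1$ are anchored in $H$, so they need no measures. For the others, discard routes exactly as at the end of Case 2. Lemma~\ref{point} gives a copy of $T$. This completes the proof of Theorem~\ref{main}.\qed

\section{Concluding remarks}
\subsubsection*{Very unbalanced trees}
For trees with a colour class smaller than $k/4$, Theorem~\ref{main}(ii) has the optimal coefficient of $|L|$, but it does not describe all the degree sequences of $T$-free graphs. The example of Section~\ref{example} suggests that a full description would have to take into account how small the small degrees are. We also do not know where between $k/5$ and $k/4$ part (i) starts to fail.

\subsubsection*{Error terms}
Our results are asymptotic, and they do not settle Conjectures~\ref{LKS} and~\ref{KPR} exactly. Some error term in Theorem~\ref{main} is unavoidable, since minimum degree above $k/2$ and a single vertex of degree above $k$ do not force all trees~\cite{HRSW}. It would be interesting to know whether $\eps$ can be taken polynomially small in $k$. Theorem~\ref{frac} has no error term, so this is a question about Sections~\ref{secgood} and~\ref{secproof} only.

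\section{Appendix: tree embedding}
Here we prove Lemmas~\ref{pack} and~\ref{point}. Implicit constants may depend on $\gamma$, $C$ and $D_*$. We use the following standard fact.

\begin{fact}\label{pair}
Let $\alpha\gg\eta$, and let $(X,X')$ be $(\eta,\alpha)$-dense. Let $U,U''\subseteq X$ and $U'\subseteq X'$ each contain at least a $\sqrt\eta$ proportion of their cluster. Call $x\in X$ \emph{typical} if it has at least $\alpha|U'|/2$ neighbours in $U'$; all but $\eta|X|$ vertices are typical. Every rooted tree of order at most $\eta\min(|X|,|X'|)$ can be embedded with its root at any given typical vertex, and its other vertices alternately in $U'$ and $U$. One specified vertex of the root's class, other than the root, may be sent to $U''$ instead.
\end{fact}
\begin{proof}
Embed greedily, always choosing a vertex which is adjacent to at least an $\alpha/2$ proportion of each of the given sets on the other side.
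\end{proof}

\begin{proof}[Proof of Lemma~\ref{pack}]
Choose $\ell$ with $\gamma,1/C,1/D_*,\alpha\gg1/\ell\gg\eta$. Call a piece \emph{large} if it has more than $\ell$ vertices or has two anchors, and \emph{small} otherwise. The \emph{type} of a small piece consists of its anchor and its numbers of odd and even vertices. There are boundedly many types. Let there be $n_i$ pieces of type $i$, with measure $\mu_i$. During the proof we \emph{postpone} some pieces, all of which have one anchor.

\medskip\noindent\emph{Step 1: choosing routes.}
Each large piece independently picks a route according to its measure, and is postponed with the remaining probability. Each vertex $x$ of $G_1$ independently joins a set $R'$ with probability $\gamma/8$, or picks a type $i$ and a route $(x,y)$ with probability $n_i\mu_i(x,y)$, or does nothing. Here $y=*$ is allowed. By the bound on the odd load, these probabilities sum to at most $1$.

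Give the route $(*,*)$ to $\lfloor n_i\mu_i(*,*)\rfloor$ pieces of type $i$. As far as possible, give the other pieces of type $i$ the routes picked for that type, and postpone those left over. Reserve $x$ for the root of a piece with route $(x,y)$, unless the piece is large and the route is regular.

If two large pieces reserve the same vertex, postpone both. If a large and a small piece do, postpone the small one. There are $O(k/\ell)$ large pieces, and each measure gives mass $O(1/k)$ to any one first vertex. So these collisions affect pieces of expected total order $O(k/\ell)$.

Consider the following quantities:
\begin{itemize}
\item the numbers of odd and of even vertices assigned to each ordered pair of clusters;
\item the numbers of all pieces, and of large pieces, whose routes start in each cluster;
\item the load on each level;
\item the total order of the large pieces with no route.
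\end{itemize}
There are $O(r^2)$ of these, and each has variance $O(\beta k^2)$. By Chebyshev's inequality, with probability at least $0.9$ all are within $\beta^{1/4}k$ of their means. With high probability, the number of routes picked for each type is within $o(k)$ of its mean. The same is true of $|R'\cap X|$ and $|R'\cap X\cap N(z)|$, for all clusters $X$ and anchors $z$.

Let $\Psi(y)$ be the sum of $|F|/k$ over all picked free routes which start in $N(y)$, where $F$ is the piece or type concerned. By spreadness, $\mathbb E\Psi(y)=O(g(y))$. Also $\operatorname{Var}\Psi(y)\le\beta\,\mathbb E\Psi(y)$. Since $g$ has sum $O(k)$, Markov's inequality shows that with probability at least $0.9$,
\begin{equation}\label{psi}
\sum_{y:\,g(y)<\delta}\Psi(y)^2=O(\delta k).
\end{equation}
Fix an outcome with all these properties, in which the collisions affect pieces of total order $O(k/\ell)$.

\medskip\noindent\emph{Step 2: regular routes.}
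By (a), throughout this step every cluster $X$ has at least $\gamma|X|/20$ vertices which are unused, unreserved and outside $R'$. These sets play the roles of $U$ and $U'$ in Fact~\ref{pair}.

Only $O(|X|/\ell)$ large pieces have routes starting in $X$. Each anchor of a piece with a regular route starting in $X$ has at least $\alpha\gamma|X|/10$ neighbours in $R'\cap X$. So Fact~\ref{pair} embeds every large piece with a regular route in its pair, with the neighbours of its anchors in $R'$. By (c), this deals with all pieces which have two anchors.

Now consider the small pieces with regular routes starting in a cluster $X$. For each $X'$, call the number of their even vertices assigned to $X'$ the \emph{quota} of $X'$. Pieces of order one are already embedded at their reserved roots. As long as more than $\eta|X|$ of the other pieces are waiting, choose a cluster $X'$ whose quota has not been reached. Some waiting piece has a root which is typical with respect to the available part of $X'$. Embed that piece in $(X,X')$, whatever its original route was. No quota is exceeded by more than $\ell$. Postpone the pieces still waiting at the end. Over all clusters they have total order at most $\eta\ell Kk$.

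\medskip\noindent\emph{Step 3: free routes.}
Embed pieces with free routes in $G_1$ at their reserved roots, avoiding all other used or reserved vertices, for as long as possible. Let $Z^*$ be the closure in $G_1$ of the final set of used and reserved vertices, so that $|Z^*|=O(k)$.

The root of a remaining piece has fewer than $\beta k$ neighbours outside $Z^*$, since otherwise we could embed the piece greedily. So it has at least $\theta k/2$ neighbours $y\in Z^*$ with $g(y)<\delta$. By \eqref{psi} and the Cauchy--Schwarz inequality, the remaining pieces have total order at most
\[\frac2\theta\sum_{y\in Z^*:\,g(y)<\delta}\Psi(y)=O(\sqrt\delta\,k/\theta).\]
Postpone them.

\medskip\noindent\emph{Step 4: postponed pieces.}
These have total order at most $2\gamma^3k$. The set $R$ is unused, and every vertex of $V(G_1)\cup R$ has at least $\gamma^2k/200$ neighbours in it. Release the roots of these pieces, and embed the pieces greedily in $R$.

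\medskip\noindent\emph{Step 5: reservoir routes.}
Embed these pieces greedily, in increasing order of the level $j$ which they load. For a route $(x,*)$, the root goes to $x$ and the even vertices go to $H$. For the route $(*,*)$, the odd vertices go to $H$. All other vertices go to unused and unreserved vertices of level $j$. While we treat level $j$, at most $(1-\gamma/5)j+20m<j$ vertices of $H$ are used. So by Lemma~\ref{clean} there is always a suitable neighbour.

\medskip\noindent\emph{Step 6: pieces anchored in $H$.}
The closure in $G_1$ of the set of used vertices always has order $O(k)<\sqrt{C'}k$. So we can embed these pieces greedily, one at a time, outside the current closure.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{point}]
Choose $\gamma,1/C,1/D_*\gg\theta\gg\delta\gg1/K\gg\alpha\gg\eta\gg1/r\gg\beta$. Let $Y=\{g\ge\delta\}$, and form $Y^+$ by adding all vertices with at least $\theta k$ neighbours in $Y$. Then $|Y^+|\le Kk$. Apply the regularity lemma to $Y^+\setminus Z$. If this set has fewer than $\theta k$ vertices, take no clusters instead.

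Discard all routes $(x,y)$ which are neither regular nor free. We count these at a given anchor. If $y\notin Y$, then $x$ has fewer than $\theta k$ neighbours outside $Y$. If $y\in Y$ and $x\notin Y^+$, then $x$ has fewer than $\theta k$ neighbours in $Y$. These two cases account for $O(\theta k^2)$ routes. In the remaining case $x,y\in Y^+\setminus Z$. Then either $xy$ is not in an $(\eta,\alpha)$-dense pair, or $x$ lies in a cluster $X$ in which the anchor has fewer than $\alpha|X|$ neighbours. This accounts for $O(\theta+\alpha K^2)k^2$ routes.

So the loss is now at most $\gamma^3k$, and Lemma~\ref{pack} applies.
\end{proof}

\end{document}
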